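\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,array}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{ex}[lem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\om}{\omega}

\begin{document}
\title[$\Z_2^n$-graded algebras and regular maps into spheres]
{$\Z_2^n$-graded algebras and the Bochnak--Kucharz conjectures on regular maps into spheres}
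\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We apply the composition formulas of perturbed $\Z_2^n$-graded algebras over local rings to construct real regular maps from $k$-dimensional varieties to the sphere $S^k$, and we match the constructions with a parity obstruction. In particular, we show that the approximation conjecture of Bochnak and Kucharz for odd $k$ holds exactly when $k+1$ is a power of $2$, determine the degrees of the regular maps $S^{p_1}\times\cdots\times S^{p_s}\to S^{p_1+\cdots+p_s}$ for all $p_1,\dots,p_s$, and confirm the conjecture of Bochnak and Kucharz on oriented boundaries.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The complex numbers, the quaternions and the octonions all arise from the group algebra of $\Z_2^n$ by twisting its product \cite{AM}. For $n\ge4$ no twisting makes the Euclidean norm multiplicative. Building on the method of Yuzvinsky \cite{Y}, Hu, Huang and Zhang \cite{HHZ} showed how much can nevertheless be saved: one perturbs the product so that more cross terms cancel, and gives up a thin set on which the perturbation breaks down. Rational composition formulas, which also hold only outside a thin set, are well suited to real algebraic geometry, where a thin set can often be absorbed into a denominator.

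Recall that a map between real algebraic sets is \emph{regular} if its components are quotients of polynomials whose denominators vanish nowhere on the source. Let $X$ be a compact connected nonsingular real algebraic set of dimension $k$. A basic problem, going back to Wood \cite{Wo}, Loday \cite{Lo}, and Bochnak and Kucharz \cite{BK1}, asks which smooth maps $X\to S^k$ are homotopic to regular maps; see \cite[Chapter 13]{BCR}. By \cite{BK2}, these are also the maps that can be approximated by regular ones. For oriented $X$, the problem is thus to determine
\[ D(X)=\{\deg f \mid f\colon X\to S^k \text{ is regular}\}. \]
Bochnak and Kucharz proposed the following two statements \cite[Conjectures 2 and 3]{BK2}.
\begin{enumerate}
\item[(A)] If $k$ is odd, then the regular maps are dense in $C^\infty(X,S^k)$ for every $X$.
\item[(B)] If $4\mid k$, $X$ is oriented and $D(X)=\{0\}$, then the disjoint union of two copies of $X$ is an oriented boundary.
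\end{enumerate}
They record (A) as known for $k=1$ and (B) as known for $k=4$.

The classical test case is a product of spheres. Loday \cite{Lo} obtained essential maps $S^p\times S^q\to S^{p+q}$ from bilinear compositions of quadratic forms. In the opposite direction, all regular maps are null homotopic when $p$ and $q$ are odd, see \cite{BK2}. The closest work to ours is the recent paper of Banecki \cite{Ba}, which proves existence results by normed bilinear maps and nonexistence results by Real K-theory. Particular cases of the classification below, both positive and negative, are therefore due to these authors.

In the present paper we decide (A) and (B) in every dimension. We prove that (A) is true if and only if $k+1$ is a power of $2$ (Theorems \ref{thm:dense} and \ref{thm:A}). For $X=S^{p_1}\times\cdots\times S^{p_s}$ and $k=\sum p_i$, we prove in Theorem \ref{thm:products} that $D(X)=\Z$ if and only if
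\begin{equation}\label{eq:digits}
\sum_{i=1}^s \bigl(p_i \bmod 2^{j+1}\bigr)<2^j
\quad\text{for every $j\ge0$ such that }\bigl(k \bmod 2^{j+1}\bigr)<2^j .
\end{equation}
If $k$ is even and some $p_i$ is odd, then $D(X)=\{0\}$, and in all the remaining cases $D(X)=2\Z$. For two factors, \eqref{eq:digits} says that $\binom{p+q}{p}$ is odd. Finally, for even $k$ and arbitrary oriented $X$, we show that $D(X)\ne\{0\}$ exactly when some algebraic complex vector bundle on $X$ has a nonzero Chern number (Theorem \ref{thm:even}). This implies (B).

The product that we use depends rationally on the left factor. The resulting composition formula is Pfister's \cite{Pf}, and its extension to local rings is classical \cite{Kn}. The passage from a composition formula to a map is a variant of the Hopf construction, see \cite{S}. What makes them effective here is that the formula is needed only in the local ring of one point. Our obstruction is expressed in Galois-equivariant cohomology, for which see \cite{BW}, and its computation is akin to that of the height of $w_1$ on a Grassmannian \cite{St}. We do not determine $D(X)$ for every $X$, and we do not claim that the maps constructed here can be chosen polynomial.

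The paper is organized as follows. Section \ref{sec:prelim} recalls the perturbed product and introduces Hopf triples. Maps of degree one and two are constructed in Section \ref{sec:construct}. Section \ref{sec:obstruct} provides the parity obstruction, and settles (A) and the case of products of spheres. Statement (B) is proved in Section \ref{sec:even}.

Throughout, $X$ is a compact connected nonsingular real algebraic set of dimension $k\ge1$; in particular it is irreducible. We write $\cR(X)$ for its ring of regular functions and $(\cO,\fm)$ for its local ring at a base point $x_0$. An element of $\cO$ is called \emph{positive} if its value at $x_0$ is positive. The Euclidean norm is denoted by $|\cdot|$, the sum of $m$ squares by $I_m$, and the least nonnegative residue of $p$ modulo $N$ by $p\bmod N$.

\section{Perturbed $\Z_2^n$-graded algebras and Hopf triples}\label{sec:prelim}

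In this section we collect the known results to be used, and reduce the construction of regular maps to a local composition problem.

\subsection{Regular maps into spheres}

The following statements are contained in Corollary 1.5 and Theorems 1.6, 1.8 and 1.7 of \cite{BK2}, respectively. The last three go back to \cite{Wo} and to earlier work of Bochnak and Kucharz.

\begin{prop}\label{prop:known}
\begin{enumerate}
\item A smooth map $X\to S^k$ is a $C^\infty$ limit of regular maps if and only if it is homotopic to a regular map.
\item $D(S^k)=\Z$.
\item If $X$ is oriented and $k$ is odd, then $2\Z\subseteq D(X)$.
\item If $X=X'\times S^p$ with $p$ and $\dim X'$ odd, then every regular map $X\to S^k$ is null homotopic.
\end{enumerate}
\end{prop}

By (2), $D(X)$ is stable under multiplication by integers. By Hopf's theorem, maps $X\to S^k$ are classified up to homotopy by their degree, taken modulo $2$ if $X$ is not orientable. Hence the regular maps are dense in $C^\infty(X,S^k)$ if and only if one of them has degree $\pm1$.

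\subsection{The perturbed product}

Let $\mu_1,\dots,\mu_n\in\cO$ be positive. On the free module $\cO\Z_2^n$ with coordinates $(a_x)_{x\in\Z_2^n}$, consider the Pfister form
\begin{equation}\label{eq:norm}
\cN(a)=\sum_{x\in\Z_2^n}\mu_1^{x_1}\cdots\mu_n^{x_n}a_x^2 .
\end{equation}
For every $a$ \emph{all of whose coordinates are units}, we define an $\cO$-linear operator $L_a$ of left multiplication. For $n=0$ it is ordinary multiplication. For $n\ge1$, write $a=(a',a'')$ and $b=(b',b'')$ according to the last coordinate of $\Z_2^n$, and put
\begin{equation}\label{eq:product}
L_ab=\Bigl(L_{a'}b'-\mu_nL_{a''}b'',\ \ L_{a''}b'+\cN(a'')^{-1}L_{a''}L_{a'}^*L_{a''}b''\Bigr).
\end{equation}
Here $*$ denotes the adjoint, and $\cN(a'')$ is positive, hence invertible. This is a doubling formula of Cayley--Dickson type whose last term has been perturbed.

\begin{lem}[Pfister]\label{lem:pfister}
For $a$ as above, $\cN(L_ab)=\cN(a)\cN(b)$ for all $b$. Moreover, $\phi\,\cN\cong\cN$ over $\cO$ for every unit $\phi$ represented by $\cN$.
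\end{lem}

\begin{proof}
Put $P=L_{a'}$, $Q=L_{a''}$, $\alpha=\cN(a')$ and $\beta=\cN(a'')$. By induction, $P^*P=PP^*=\alpha$ and $Q^*Q=\beta$. The norms of the two components of \eqref{eq:product} are therefore
\[
\alpha\cN(b')+\mu_n^2\beta\cN(b'')-2\mu_n\langle Pb',Qb''\rangle
\quad\text{and}\quad
\beta\cN(b')+\alpha\cN(b'')+2\langle Pb',Qb''\rangle .
\]
The first plus $\mu_n$ times the second equals $\cN(a)\cN(b)$.

Now let $\phi=\cN(a)$ be a unit, with $a$ arbitrary. Choose a real vector $\tilde a\ne a(x_0)$ which has no zero coordinate and has the same norm at $x_0$ as $a(x_0)$. The reflection of $\cN$ in the constant vector $a(x_0)-\tilde a$ is defined over $\cO$. It carries $a$ to a vector of norm $\phi$ whose coordinates are units, so the first assertion applies.
\end{proof}

We shall also use Witt cancellation for nondegenerate diagonal forms over $\cO$. It follows from the usual argument: if $q(a)=q(b)$ is a unit, then one of $q(a\pm b)$ is a unit, and so a reflection carries $a$ to $\pm b$.

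\subsection{Hopf triples}

\begin{defi}
A \emph{Hopf triple} $(F,u,v)$ on $X$ consists of a function $u\in\cR(X)$ which vanishes at $x_0$ and is positive elsewhere, a vector $F\in\cO^k$, and a positive element $v\in\cO$, such that
\begin{equation}\label{eq:triple}
|F|^2=uv .
\end{equation}
Its \emph{index} is the absolute value of the local degree of $F$ at the isolated zero $x_0$.
\end{defi}

Note that only $u$ is required to be defined on the whole of $X$.

\begin{prop}\label{prop:hopf}
If $X$ has a Hopf triple of index $e$, then it has one of index $e$ whose entries are regular on $X$ and satisfy $v\ge0$ and $u+v=1$. Moreover, there is a regular map $X\to S^k$ of degree $\pm e$.
\end{prop}

\begin{proof}
Multiply $F$ by a positive common denominator $b\in\cR(X)$ of $F$ and $v$, and multiply $v$ by $b^2$. Then \eqref{eq:triple} holds on $X$. It follows that $v\ge0$ and $u+v>0$ everywhere, so we may divide $F$, $u$ and $v$ by $u+v$. Now $f=(v-u,2F)$ is a regular map into $S^k$. The only preimage of $(1,0)$ is $x_0$, and the local degree there is $\pm e$.
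\end{proof}

A triple as in the proposition is called \emph{normalized}. It satisfies
\begin{equation}\label{eq:vsquares}
v=v^2+|F|^2 .
\end{equation}

\section{Regular maps of degree one and two}\label{sec:construct}

\subsection{Basic ideas}

A point of $X$ can always be cut out by $k+1$ functions, and the sum of their squares is a candidate for $u$. Near the point, $u$ is a quadratic form in $k$ local coordinates with coefficients in $\cO$. Our task is to make this form similar to $I_k$. The following definition describes the situation in which Lemma \ref{lem:pfister} can be used for that purpose.

\begin{defi}
Let $k=Ar$. A \emph{block system of width $A$} on $X$ consists of vectors $w_1,\dots,w_r\in\cR(X)^A$ and a function $\gamma\in\cR(X)$ such that
\begin{enumerate}
\item the $k$ components of the $w_i$ are local coordinates centered at $x_0$;
\item $\gamma=\sum_i c_i|w_i|^2$ with $c_i\in\cO$;
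\item $x_0$ is the only common zero of $\gamma,w_1,\dots,w_r$.
\end{enumerate}
\end{defi}

\begin{ex}\label{ex:any}
Every $X$ has a block system of width $1$. Take affine functions $w_1,\dots,w_k$ which are local coordinates centered at $x_0$, and let $\gamma=|x-x_0|^{2k+2}$. Then $\gamma\in\fm^{k+1}\subseteq(w_1^2,\dots,w_k^2)$.
\end{ex}

\begin{ex}\label{ex:spheres}
Let $X=\prod S^{p_i}$, where $A$ divides every $p_i$. Write the points of $S^{p_i}$ as $(\xi_i,y_i)\in\R\times\R^{p_i}$, with base point $(1,0)$. Cut the $y_i$ into blocks of length $A$, and put
\[ \gamma=\sum_i(1-\xi_i)=\sum_i\frac{|y_i|^2}{1+\xi_i}. \]
This is a block system of width $A$.
\end{ex}

\subsection{The case in which $k=2^a(2^c-1)$}

\begin{prop}\label{prop:run}
Let $k=2^a(2^c-1)$. If $X$ has a block system of width $2^a$, then it has a Hopf triple of index one.
\end{prop}

\begin{proof}
Put $A=2^a$, $r=2^c-1$ and $u=\gamma^2+\sum|w_i|^2$. For $0\le i\le r$ let
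\[
\phi_i=1+\sum_{l\le i}c_l^2|w_l|^2,\qquad \gamma_i=\sum_{l>i}c_l|w_l|^2 ,
\]
and for $i\ge1$ let $w_i'=(1+c_i\gamma_i/\phi_i)\,w_i$. The $\phi_i$ are positive, and $w'=(w_1',\dots,w_r')$ is again a system of local coordinates. Completing the square gives
\[
\frac{\gamma_{i-1}^2}{\phi_{i-1}}+|w_i|^2=\frac{\gamma_i^2}{\phi_i}+\frac{\phi_i}{\phi_{i-1}}|w_i'|^2 .
\]
Summing over $i$, we obtain $u=q(w')$, where
\[ q=\frac{\phi_1}{\phi_0}I_A\perp\cdots\perp\frac{\phi_r}{\phi_{r-1}}I_A . \]

The form $I_A\perp\phi_{i-1}I_A$ is of type \eqref{eq:norm}, and it represents $\phi_i=|c_iw_i|^2+\phi_{i-1}$. By Lemma \ref{lem:pfister},
\[ I_A\perp\phi_{i-1}I_A\cong\phi_iI_A\perp\frac{\phi_i}{\phi_{i-1}}I_A . \]
Starting from $\phi_0=1$ and using this for $i=1,\dots,r$ in turn, we get $I_{k+A}\cong q\perp\phi_rI_A$.

On the other hand, $k+A=2^{a+c}$, and $\phi_r$ is a sum of $k+1\le k+A$ squares. So Lemma \ref{lem:pfister} also gives $I_{k+A}\cong\phi_rI_{k+A}$. By cancellation, $q\cong\phi_rI_k$. Thus $u=\phi_r|Tw'|^2$ for some $T\in\mathrm{GL}_k(\cO)$, and $(Tw',u,\phi_r^{-1})$ is the required triple.
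\end{proof}

Together with Example \ref{ex:any} and Proposition \ref{prop:hopf}, this proves the positive half of our answer to (A).

\begin{thm}\label{thm:dense}
If $k+1$ is a power of $2$, then the regular maps are dense in $C^\infty(X,S^k)$ for every compact connected nonsingular real algebraic set $X$ of dimension $k$. \qed
\end{thm}

\subsection{Descent along a $\Z_2^n$-graded extension}

To treat other dimensions, we split each sphere into two smaller ones. Let $p_i=d_i+m_i$ with $d_i,m_i\ge0$, and suppose that $d=\sum d_i$ and $m=\sum m_i$ are positive. Put
\[
X=\prod_iS^{p_i},\qquad Y=\prod_{d_i>0}S^{d_i},\qquad Z=\prod_{m_i>0}S^{m_i}.
\]
Choose base points in $Y$ and $Z$, and let $\hat\cO$ be the local ring of $Y\times Z$ at the resulting point.

\begin{lem}\label{lem:descent}
Let $u_1\in\cR(Y)$ and $u_2\in\cR(Z)$ vanish at the base points and be positive elsewhere. Let $\beta\in\cR(Y)$ be nonnegative, and positive at the base point. Suppose that for every unit $\lambda\in\hat\cO$ there is $\hat F\in\hat\cO^k$, of local degree $\pm e$, such that $|\hat F|^2$ is a unit multiple of $u_1+\beta\lambda^2u_2$. Then $X$ has a Hopf triple of index $e$.
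\end{lem}

\begin{proof}
Let $J=\{i\mid d_i>0,\ m_i>0\}$. For $i\in J$, write the points of $S^{p_i}$ as $(x_i,y_i)\in\R^{m_i+1}\times\R^{d_i}$. Let $B$ be the ring of polynomial functions on $X$, and consider the $\Z_2^J$-graded algebra
\[ \hat B=B[\xi_i\mid i\in J]\big/\bigl(\xi_i^2-|x_i|^2\mid i\in J\bigr). \]
It is a free $B$-module. Let $\hat X$ be its set of real points, and put $\xi=\prod_{i\in J}\xi_i$. The points $(\xi_i,y_i)\in S^{d_i}$ and $x_i/\xi_i\in S^{m_i}$, together with the factors outside $J$, define a polynomial map $\hat X\to Y$ and an isomorphism
\[ \hat B[1/\xi]\cong\R[Y\times Z][1/\xi]. \]
After rotating the spheres, we may assume that all $\xi_i$ equal $1$ at the base point of $Y$. The base point of $Y\times Z$ then corresponds to a point $\hat x_0\in\hat X$ with local ring $\hat\cO$. Let $x_0$ be its image in $X$. The projection $\hat X\to X$ is a local diffeomorphism at $\hat x_0$.

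Let $b_1$ be a polynomial without zeros on $Y$ which clears the denominators of $u_1$ and $\beta$. Let $b_2$ be such a polynomial on $Z$ for $u_2$. Take $\lambda=\xi^Mb_2$, with $M$ so large that $\lambda^2u_2\in\xi\hat B$. Then
\[ U=b_1^2\,(u_1+\beta\lambda^2u_2) \]
belongs to $\hat B$, and both summands are nonnegative on $\hat X$. At a zero of $U$ we have $u_1=0$, hence $\xi=1$ and $\beta\lambda^2>0$, hence $u_2=0$. So $\hat x_0$ is the only zero of $U$ on $\hat X$.

Let $u\in B$ be the norm of $U$, that is, the product of its images under all sign changes of the $\xi_i$. Every point above a real point of $X$ is real. Therefore $u$ vanishes at $x_0$ and is positive elsewhere, and $u/U$ is a positive element of $\hat\cO$.

We claim that the natural map
\begin{equation}\label{eq:iso}
\cO/(u)\longrightarrow\hat\cO/(U)
\end{equation}
is an isomorphism. Put $C=\cO\otimes_B\hat B$. Then $C/\fm C$ is a product of copies of $\R$, one for each point above $x_0$, and $U$ vanishes in exactly one of them. By Nakayama's lemma, $C/(U)$ is generated by $1$ over $\cO$. Hence $C/(U)=\cO/\mathfrak a$, where $\mathfrak a$ is the zeroth Fitting ideal of $C/(U)$. This ideal is generated by the determinant of multiplication by $U$ on $C$, which is $u$. In particular $C/(U)$ is local, so it equals its localization $\hat\cO/(U)$. The claim follows.

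Take $\hat F$ as in the hypothesis. By \eqref{eq:iso}, there is $F\in\cO^k$ with $F\equiv\hat F \pmod U$, and $|F|^2=uv$ for some $v\in\cO$. Near the base point we have $|F-\hat F|=O(U)=O(|\hat F|^2)$. Thus $|F|/|\hat F|$ tends to $1$, which shows that $v$ is positive. The same estimate shows that $F$ and $\hat F$ have the same local degree.
\end{proof}

\subsection{Products of spheres}

We apply the lemma in two ways.

\begin{prop}\label{prop:one}
If \eqref{eq:digits} holds, then $X=\prod S^{p_i}$ has a Hopf triple of index one.
\end{prop}

\begin{proof}
We use induction on $k$. Let the highest maximal run of ones in the binary expansion of $k$ occupy the positions $a,\dots,a+c-1$. Put $m_i=p_i\bmod 2^a$ and $d_i=p_i-m_i$. Then $m<2^a$: this is clear if $a=0$, and otherwise it follows from \eqref{eq:digits} with $j=a-1$. Consequently $m=k\bmod 2^a$ and $d=2^a(2^c-1)$. By Example \ref{ex:spheres} and Propositions \ref{prop:run} and \ref{prop:hopf}, $Y$ has a normalized triple $(F_1,u_1,v_1)$ of index one. If $m=0$, we are done.

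Suppose that $m>0$. The $m_i$ again satisfy \eqref{eq:digits}, since the conditions with $j<a$ are unchanged and the others follow from $m<2^a$. By induction, $Z$ has a normalized triple $(F_2,u_2,v_2)$ of index one.

By \eqref{eq:vsquares}, $v_2$ is a sum of $m+1\le2^a$ squares. As $2^a$ divides $d$, Lemma \ref{lem:pfister} provides $T\in\mathrm{GL}_d(\hat\cO)$ with $|Ty|^2=v_2|y|^2$ for all $y$. For a unit $\lambda\in\hat\cO$, put $\hat F=(TF_1,\ v_1\lambda F_2)$. Then
\[ |\hat F|^2=v_1v_2\,(u_1+v_1\lambda^2u_2). \]
Up to sign, $\hat F$ has the same local degree as $(F_1,F_2)$, namely one. Now apply Lemma \ref{lem:descent} with $\beta=v_1$.
\end{proof}

\begin{prop}\label{prop:two}
If all $p_i$ are even and $k\ge4$, then $X=\prod S^{p_i}$ has a Hopf triple of index two.
\end{prop}

\begin{proof}
Take $m_1=2$ and $m_i=0$ for $i>1$, so that $Z=S^2$. By Example \ref{ex:spheres}, $Y$ has a block system $w_1,\dots,w_r,\gamma$ of width $2$, with $k=2r+2$. Regard the $w_i$ as complex-valued functions. Let $\kappa\in\cR(Y)$ be a common denominator of the $c_i$ which is positive at the base point, and define maps $Y\to\C^{r+1}$ by
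\[ W=(w_1,\dots,w_r,\gamma),\qquad \nu=\kappa\,(c_1w_1,\dots,c_rw_r,-1). \]
They are orthogonal for the Hermitian product. Put $u_1=|W|^2$ and $\beta=|\nu|^2$.

Write the points of $Z$ as $(t,z)\in\R\times\C$, with base point $(1,0)$. Put $u_2=(1-t)^2$ and $g=z^2/(1+t)$, so that $|g|^2=u_2$. For a unit $\lambda\in\hat\cO$, the vector $\hat F=W+\lambda g\nu$ has values in $\C^{r+1}=\R^k$ and satisfies
\[ |\hat F|^2=u_1+\beta\lambda^2u_2 . \]
For $0\le\tau\le1$, the vectors with components $(1+\tau\lambda\kappa c_ig)w_i$ and $\tau\gamma-\lambda\kappa g$ have no zero in a fixed punctured neighborhood of the base point. They join $\hat F$ to $(w_1,\dots,w_r,-\lambda\kappa g)$, whose local degree is $\pm2$. Lemma \ref{lem:descent} completes the proof.
\end{proof}

\section{A parity obstruction}\label{sec:obstruct}

In this section we show that the constructions above are optimal.

\subsection{The class of the real locus}

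Let $V$ be a smooth projective geometrically irreducible variety of dimension $k$ over $\R$, and let $G=\mathrm{Gal}(\C/\R)$. We write
\[ H(V)=H_G^*(V(\C);\F_2) \]
for Borel cohomology. It is an algebra over $H^*(BG;\F_2)=\F_2[\om]$. In any given range of degrees, it is the cohomology of the closed manifold $V(\C)\times_GS^\ell$ with $\ell$ large. So there are functorial $\F_2[\om]$-linear Gysin maps. For the inclusion $\iota\colon V(\R)\to V(\C)$, put
\[ \theta_V=\iota_*1\in H^k(V). \]

\begin{lem}\label{lem:transfer}
Let $V$ and $V'$ be such varieties of the same dimension, with nonempty connected real loci. Suppose that there is a regular map $f\colon V(\R)\to V'(\R)$ of odd degree. If $\om^a\theta_V\in\om^bH(V)$, then $\om^a\theta_{V'}\in\om^bH(V')$.
\end{lem}

\begin{proof}
The map $f$ extends to a morphism on a Zariski open set $V_0\supseteq V(\R)$. By Hironaka's resolution of indeterminacy \cite{H}, there are a smooth projective real variety $\tilde V$ and a birational morphism $\pi\colon\tilde V\to V$, which is an isomorphism over $V_0$, such that $g=f\pi$ is a morphism.

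Since $\pi$ is a diffeomorphism over a neighborhood of $V(\R)$, we have $\theta_{\tilde V}=\pi^*\theta_V$. By functoriality of Gysin maps, $g_*\theta_{\tilde V}=(\deg f)\,\theta_{V'}=\theta_{V'}$. Hence the $\F_2[\om]$-linear map $g_*\pi^*$ sends $\theta_V$ to $\theta_{V'}$.
\end{proof}

\subsection{The case of a sphere}

Let $Q_p\subset\bbP^{p+1}$ be the quadric $x_0^2+\cdots+x_p^2=t^2$, whose real locus is $S^p$, and write $\theta_p=\theta_{Q_p}$. The tautological line bundle $L$ is a $G$-equivariant real plane bundle, and conjugation reverses its orientation. Its total Stiefel--Whitney class is therefore $1+\om+h$, with $h$ of degree $2$.

Define homogeneous polynomials $\bar w_n\in\F_2[\om,h]$ of degree $n$ by $\sum_n\bar w_n=(1+\om+h)^{-1}$. If $N$ is a power of $2$ and $l\ge1$, then
\begin{equation}\label{eq:wbar}
\bar w_n\equiv\om^n \pmod h,\qquad
\bar w_{2l}\equiv h^l \pmod\om,\qquad
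\bar w_{Nl-1}=\om^{N-1}\,\bar w_{l-1}^{\,N}.
\end{equation}
The first two formulas are immediate. For the third, write formally $\om=x+y$ and $h=xy$. Then $\om\bar w_{n-1}=x^n+y^n$, and so $\om\bar w_{Nl-1}=(\om\bar w_{l-1})^N$.

\begin{lem}\label{lem:divisible}
In $H(Q_p)$ one has $\om^i\theta_p=\bar w_{p+i}$ for all $i\ge0$. Consequently, for every power $N\ge1$ of $2$,
\begin{equation}\label{eq:divisible}
\om^{N-1-(p\bmod N)}\,\theta_p\in\om^{N-1}H(Q_p).
\end{equation}
\end{lem}

\begin{proof}
Consider the equivariant bundle map $L\to\R^{p+1}$ given by $(x,t)\mapsto\operatorname{Re}x$. If $x$ is purely imaginary, then so is $t$, and $[x:t]$ is a real point. Hence this map is injective over $Q_p(\C)\setminus S^p$. There $L$ has a complement of rank $p-1$ in a trivial bundle, so $\bar w_{p+i}$ vanishes. By the Gysin sequence, $\bar w_{p+i}=\iota_*\alpha$ for some $\alpha\in H^*(S^p;\F_2)[\om]$.

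The normal bundle of $S^p$ is $TS^p$ with $G$ acting by $-1$. As $w(TS^p)=1$, its top Stiefel--Whitney class is $\om^p$. Thus $\iota^*\bar w_{p+i}=\om^p\alpha$. On the other hand, $L$ has the invariant section $(x,1)$ over $S^p$, so $\iota^*h=0$ and $\iota^*\bar w_{p+i}=\om^{p+i}$. It follows that $\alpha=\om^i$. The last formula of \eqref{eq:wbar} now gives \eqref{eq:divisible}.
\end{proof}

\begin{lem}\label{lem:notdivisible}
Let $N\ge2$ be a power of $2$ with $(k\bmod N)<N/2$. Then
\[ \om^{N/2-1}\theta_k\notin\om^{N-1}H(Q_k). \]
\end{lem}

\begin{proof}
Write $k=k_0+b$ with $b=k\bmod N$, and suppose that the assertion fails. After multiplying by $\om^{N/2-1-b}$, we get
\begin{equation}\label{eq:eta}
\om^{N-2-b}\theta_k=\om^{N-1}\eta,\qquad \eta\in H^{k_0-1}(Q_k).
\end{equation}
At a real point, $\theta_k$ restricts to $\om^k$ and $h$ restricts to $0$. So $\eta$ has nonzero restriction to that point, and in particular $k_0>0$.

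By the Lefschetz hyperplane theorem, the cohomology of the pair $(\bbP^{k+1}(\C),Q_k(\C))$ vanishes in degrees at most $k$. Hence so does its equivariant cohomology, and $\eta$ comes from $H(\bbP^{k+1})$. This ring is generated by $\om$ and $h$, by the Leray--Hirsch theorem. Thus $\eta=P(\om,h)$ for a homogeneous polynomial $P$, and the restriction to a real point shows that $h\nmid P$.

Now restrict \eqref{eq:eta} to the subquadric given by $t=0$ and $x_i=0$ for $i>k_0$. It has no real point, so $\theta_k$ restricts to zero. Its quotient by $G$ is the Grassmannian of planes in $\R^{k_0+1}$, and $L$ descends to the tautological bundle. By Borel's description \cite{Bo}, the cohomology ring of this Grassmannian is $\F_2[\om,h]/(\bar w_{k_0},\bar w_{k_0+1})$. Since $\bar w_{k_0+1}=\om\bar w_{k_0}+h\bar w_{k_0-1}$, we obtain a polynomial identity
\[ \om^{N-1}P=P_1\bar w_{k_0}+P_2\,h\,\bar w_{k_0-1} \]
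with $P_1$ homogeneous of degree $N-2$. By \eqref{eq:wbar}, $\om^{N-1}$ divides $\bar w_{k_0-1}$, while $\om$ does not divide $\bar w_{k_0}$. Hence $\om^{N-1}$ divides $P_1$, which forces $P_1=0$. But then $h\mid P$, a contradiction.
\end{proof}

\subsection{The degrees for products of spheres}

We can now combine the obstruction with the results of Section \ref{sec:construct}.

\begin{thm}\label{thm:products}
Let $X=S^{p_1}\times\cdots\times S^{p_s}$ with all $p_i\ge1$, and let $k=\sum p_i$. Then
\[
D(X)=\begin{cases}
\Z, & \text{if \eqref{eq:digits} holds;}\\
\{0\}, & \text{if $k$ is even and some $p_i$ is odd;}\\
2\Z, & \text{otherwise.}
\end{cases}
\]
\end{thm}

\begin{proof}
The first case follows from Propositions \ref{prop:one} and \ref{prop:hopf}, and the second from Proposition \ref{prop:known}(4). In the third case, either $k$ is odd, or all $p_i$ are even and $k\ge4$. So $2\Z\subseteq D(X)$ by Proposition \ref{prop:known}(3) or Proposition \ref{prop:two}. It remains to exclude odd degrees when \eqref{eq:digits} fails.

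In that case there is a power $N=2K$ of $2$ such that
\[ (k\bmod N)<K\quad\text{and}\quad\sum_i b_i\ge K,\qquad\text{where } b_i=p_i\bmod N . \]
Let $V=\prod Q_{p_i}$. Then $\theta_V$ is the product of the pullbacks of the $\theta_{p_i}$. We claim that
\begin{equation}\label{eq:claim}
\om^{K-1}\theta_V\in\om^{N-1}H(V).
\end{equation}
There are two cases.
\begin{enumerate}
\item Some $b_i\ge K$. Then $N-1-b_i\le K-1$, and \eqref{eq:claim} follows from \eqref{eq:divisible} for this one factor.
\item All $b_i<K$. Then $b_i=p_i\bmod K$. Applying \eqref{eq:divisible} with $K$ in place of $N$, we find classes $\eta_i$ with $\om^{K-1}\theta_{p_i}=\om^{K-1+b_i}\eta_i$. Substituting for one factor at a time gives
\[ \om^{K-1}\theta_V=\om^{K-1+\sum b_i}\,\eta_1\cdots\eta_s , \]
and the exponent is at least $N-1$.
\end{enumerate}
By Lemmas \ref{lem:transfer} and \ref{lem:notdivisible}, relation \eqref{eq:claim} rules out a regular map $X\to S^k$ of odd degree.
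\end{proof}

\begin{cor}
The regular maps are dense in $C^\infty(S^p\times S^q,S^{p+q})$ if and only if $\binom{p+q}{p}$ is odd.
\end{cor}

\begin{proof}
By Lucas's theorem, the binomial coefficient is odd exactly when $p$ and $q$ have no binary digit $1$ in common. If they have none, then no carry occurs in their sum, and \eqref{eq:digits} holds. Otherwise \eqref{eq:digits} fails at the lowest position $j$ of a common digit $1$.
\end{proof}

\begin{ex}
Some values given by Theorem \ref{thm:products} are listed below.
\[
\setlength{\extrarowheight}{3pt}
\begin{array}{c|c||c|c}\hline
X & D(X) & X & D(X)\\ \hline
S^2\times S^3 & 2\Z & S^3\times S^4 & \Z\\ \hline
S^8\times S^8 & 2\Z & S^{21}\times S^{74} & \Z\\ \hline
(S^1)^5 & 2\Z & (S^1)^7 & \Z\\ \hline
(S^2)^{12} & 2\Z & S^4\times S^4\times S^5 & \Z\\ \hline
\end{array}
\]
\end{ex}

Statement (A) is now settled for every $k$.

\begin{thm}\label{thm:A}
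For $k\ge1$, the following are equivalent.
\begin{enumerate}
\item The regular maps are dense in $C^\infty(X,S^k)$ for every compact connected nonsingular real algebraic set $X$ of dimension $k$.
\item There is a regular map $(S^1)^k\to S^k$ of odd degree.
\item $k+1$ is a power of $2$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2), and (3) implies (1) by Theorem \ref{thm:dense}. If (2) holds, then by Theorem \ref{thm:products} condition \eqref{eq:digits} holds with all $p_i=1$. It says that $k<2^j$ whenever the $j$-th binary digit of $k$ is zero, which is (3).
\end{proof}

\section{The case of even dimension}\label{sec:even}

In this section $X$ is oriented and $k=2n$. The degree of a map $g\colon X\to\R^{k+1}\setminus\{0\}$ means the degree of $g/|g|$. We first map $X$ into a sphere with perturbed norm, and then remove the perturbation by squaring in $\Z_2$-graded algebras.

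\subsection{Removing a perturbation of the norm}

\begin{lem}\label{lem:untwist}
Let $q$ be a quadratic form in $k+1$ variables over $\cR(X)$ which is positive definite at every point and has determinant $1$. If $g\in\cR(X)^{k+1}$ satisfies $q(g)=1$, then $2^k\deg g\in D(X)$.
\end{lem}

\begin{proof}
The Gram--Schmidt process diagonalizes $q$ by a unipotent triangular matrix over $\cR(X)$, and such a matrix does not change the degree of $g$. So we may assume that
\[ \sum_{i=0}^k\mu_ig_i^2=1,\qquad \mu_i>0 \text{ on } X,\qquad \prod_i\mu_i=1 . \]
Put $t=\mu_0g_0^2+\mu_1g_1^2$, so that $0\le t\le1$, and define the regular map
\[ g'=\frac1{2-t}\,\bigl(\mu_0g_0^2-\mu_1g_1^2,\ 2g_0g_1,\ 2g_2,\ \dots,\ 2g_k\bigr). \]
Its norm with respect to the weights $(1,\mu_0\mu_1,\mu_2,\dots,\mu_k)$ is
\[ \frac{t^2+4(1-t)}{(2-t)^2}=1 . \]
By deforming the positive coefficients to $1$, we see that $g'$ is homotopic in $\R^{k+1}\setminus\{0\}$ to the composite of $g$ with the map $(z,y)\mapsto(z^2,y)$ of $\C\times\R^{k-1}$. Hence $\deg g'=2\deg g$. Repeat this step with the pairs of coordinates $(1,2),\dots,(k-1,k)$. After $k$ steps all the weights are $1$.
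\end{proof}

\begin{cor}\label{cor:untwist}
If $a,b\in\cR(X)^{k+1}$ satisfy $|a|^2-|b|^2=1$ and $\langle a,b\rangle=0$, then $2^k\deg a\in D(X)$.
\end{cor}

\begin{proof}
Put $\phi=|a|^2=1+|b|^2$ and
\[ q(y)=|y|^2+\langle b,y\rangle^2+(\phi^{-2}-\phi^{-1})\langle a,y\rangle^2 . \]
The eigenvalues of $q$ are $\phi^{-1},\phi,1,\dots,1$, and $q(a)=1$.
\end{proof}

\subsection{Chern numbers and oriented boundaries}

An \emph{algebraic complex vector bundle} on $X$ is the image of a regular map $\Pi$ from $X$ to the Hermitian projectors of some $\C^N$. These bundles are closed under sums, tensor products, exterior powers, orthogonal complements and regular pullbacks, and $TX\otimes\C$ is one of them \cite[Chapter 12]{BCR}. Their smooth sections are $C^\infty$ limits of regular sections, as one sees by applying $\Pi$ to polynomial approximations.

\begin{thm}\label{thm:even}
For an oriented $X$ of dimension $k=2n$, the following are equivalent.
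\begin{enumerate}
\item $D(X)\ne\{0\}$.
\item Some algebraic complex vector bundle on $X$ has a nonzero Chern number.
\item Some algebraic complex vector bundle $E$ on $X$ has $c_n(E)[X]\ne0$.
\end{enumerate}
For $E$ as in {\rm(3)}, one has $2^kc_n(E)[X]\in D(X)$.
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2). This implication is well known. Let $\Gamma_0,\dots,\Gamma_k$ be anticommuting Hermitian involutions of $\C^{2^n}$. The projector $\frac12(1+\sum x_i\Gamma_i)$ defines the Bott bundle on $S^k$, which has $c_n\ne0$ \cite{ABS}. Pull it back by a regular map of nonzero degree.

(2)$\Rightarrow$(3). Let $E_0$ have a nonzero Chern number. Then some monomial of total degree $n$ in the classes $\mathrm{ch}_l(E_0)$, $l\ge1$, is nonzero. For integers $m_1,\dots,m_n$, consider $\sum_jm_j\psi^j[E_0]$, where the $\psi^j$ are the Adams operations. Up to a trivial summand, this is the class of an algebraic bundle $E$. We have $\mathrm{ch}_l(E)=M_l\,\mathrm{ch}_l(E_0)$ for $l\ge1$, where $M_l=\sum_jm_jj^l$. The formula
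\[ c(E)=\exp\sum_{l\ge1}(-1)^{l-1}(l-1)!\,M_l\,\mathrm{ch}_l(E_0) \]
shows that $c_n(E)[X]$ is a nonzero polynomial in $M_1,\dots,M_n$. These are independent linear forms in the $m_j$, so $c_n(E)[X]\ne0$ for some choice of the $m_j$.

(3)$\Rightarrow$(1). If the rank of $E$ exceeds $n$, then $E$ has a regular section without zeros, and we pass to its orthogonal complement. So assume that $E$ has rank $n$, with projector $\Pi$ on $\C^N$. Choose a regular section $\sigma$ transverse to the zero section. Its zeros, counted with signs, add up to $c_n(E)[X]$; in particular it has a zero. Choose a constant linear map $A\colon\C^N\to\C^n$ which is bijective on the fibers of $E$ over these zeros. Put
\[
S=A\Pi A^*,\qquad u=|\sigma|^2,\qquad v=\det S,\qquad y=A\sigma,\qquad y'=\operatorname{adj}(S)\,y .
\]
The matrix $S$ and its adjugate are positive semidefinite, and $u+v>0$ on $X$.

Where $v>0$, we have $\sigma=\Pi A^*S^{-1}y$ and hence $u=y^*S^{-1}y$. This set is dense, so
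\begin{equation}\label{eq:yy}
y^*y'=uv\quad\text{on } X .
\end{equation}
Define regular maps into $\R\times\C^n=\R^{k+1}$ by
\[
a=\frac{(v-u,\ y+y')}{u+v},\qquad b=\frac{\bigl(0,\ \sqrt{-1}\,(y-y')\bigr)}{u+v}.
\]
By \eqref{eq:yy}, $|a|^2-|b|^2=1$. Since $y^*y'$ is real, the Hermitian product of $y+y'$ and $y-y'$ is real, and therefore $\langle a,b\rangle=0$ in $\R^{k+1}$.

It remains to compute $\deg a$. The matrix $1+\operatorname{adj}(S)$ is positive definite. So $a$ lies on the positive first axis exactly when $y=0$ and $v>u$. By \eqref{eq:yy}, this happens exactly at the zeros of $\sigma$. Near each of them, $y+y'$ is the image of $\sigma$ under a complex linear trivialization of $E$, which preserves the orientation. Hence $\deg a=\pm c_n(E)[X]$, and Corollary \ref{cor:untwist} finishes the proof.
\end{proof}

\begin{cor}
Statement {\rm(B)} holds in every dimension divisible by $4$.
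\end{cor}

\begin{proof}
Suppose that $D(X)=\{0\}$. By Theorem \ref{thm:even}, all Chern numbers of $TX\otimes\C$ vanish, so all Pontryagin numbers of $X$ vanish. Then all Pontryagin and Stiefel--Whitney numbers of $X\sqcup X$ are zero. By Wall's theorem \cite{Wa}, a closed oriented manifold with this property is an oriented boundary.
\end{proof}

\end{document}
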